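# A counterexample to the quadratic mating conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quadratic mating conjecture asserts that two quadratic polynomials with connected, locally connected Julia sets can be mated to a rational map unless they lie in conjugate limbs of the Mandelbrot set. We disprove it. In our examples the topological mating exists but is not conjugate to any rational map. Such examples are dense among pairs of boundary points of the Mandelbrot set that do not lie in conjugate limbs.

## 1. Introduction

Let $M$ be the Mandelbrot set and $\mathbb T=\mathbb R/\mathbb Z$. Suppose $p,q\in M$ and the filled Julia sets $K_p,K_q$ of $z^2+p$, $z^2+q$ are locally connected. Glue the landing point of each external ray $t$ of $K_p$ to that of the ray $-t$ of $K_q$. If the quotient is a sphere, the two polynomials induce a branched covering of it, the *topological mating*. A *geometric mating* is a rational map conjugate to this covering by a homeomorphism that is conformal on the interiors of $K_p$ and $K_q$.

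**Quadratic mating conjecture** (see [Mi]; in this form, [J, Conjecture 2.4]). *The geometric mating exists unless $p$ and $q$ lie in conjugate limbs of $M$.*

**Previous results.** The conjecture is known in the following cases, among others:

- postcritically finite pairs (Rees, Shishikura and Tan Lei [T, Sh]);
- geometrically finite pairs (Haïssinsky and Tan Lei [HT]);
- pairs with fixed Siegel disks of bounded type (Yampolsky and Zakeri [YZ]), and several other classes with one such polynomial [BV, FY, FZ];
- large classes of matings with $z^2-1$ [AY, Du, Y], including the non-renormalizable polynomials with all cycles repelling.

Jung [J, Theorem 4.2] and Ventilari Sodré [VS] obtain topological matings for further families by bounding ray connections. Epstein showed that mating is not continuous; see [B+] and [J, §3.5]. Shishikura and Tan Lei [ST] found a *cubic* topological mating with no geometric mating. To my knowledge, no quadratic counterexample was known.

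**Theorem.** *Let $p_0,q_0\in\partial M$ not lie in conjugate limbs. Every neighborhood of $(p_0,q_0)$ contains uncountably many pairs $(p,q)$, in non-conjugate limbs, such that:*

1. *both polynomials are at most finitely renormalizable and have only repelling cycles in $\mathbb C$, so their Julia sets are locally connected;*
2. *the ray equivalence classes are trees of uniformly bounded diameter, and the topological mating exists;*
3. *the topological mating is not topologically conjugate to any rational map.*

Whether the *topological* mating always exists in non-conjugate limbs is not decided here.

**Idea of the proof.** We arrange that one critical point of the mating is eventually mapped to the other, as in [J, Theorem 3.9]. We construct a Cantor set of angles which the two polynomials together glue into a locally connected continuum. In a rational realization, this continuum would be a copy of the Julia set of some $z^4+c$. This quartic polynomial undergoes infinitely many satellite bifurcations, although neither quadratic polynomial is infinitely renormalizable. If the rotation numbers tend to zero fast enough, the mechanism of Douady and Sørensen [So] contradicts local connectivity.

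## 2. Background

Let $D(x)=2x$ on $\mathbb T$, and let $u$ be a non-periodic angle. The two points of $D^{-1}(u)$ cut $\mathbb T$ into two closed half-circles. A *$u$-word* of $x$ is a finite or infinite sequence of these half-circles containing $x,Dx,D^2x,\dots$ in turn.

An orbit meets $D^{-1}(u)$ at most once. So $x$ has one or two words of a given finite length, namely those of the points just to its left and right. Pulling back step by step gives:

**(W)** If $x$ has only one word of length $n$, then $x$ is the only point with this word and with $n$-th image $D^nx$.

Two angles are *$u$-related* if they have a common infinite word. This is a closed condition on $u$ and the two angles. If $u$ is related only to itself, the relation is transitive: when $D^jy=u$, every angle related to $y$ is also sent to $u$ by $D^j$.

The unique infinite word $\nu_1\nu_2\dots$ of $u$ is its kneading sequence. Call $u$ *regular* if it is strictly preperiodic, or if it is irrational and only finitely many $n$ satisfy

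$$\nu_{i+n}=\nu_i\quad\text{for all $i$ not divisible by $n$.}\tag{1}$$

We use the following known results. A dendrite is a locally connected continuum containing no Jordan curve.

**(F1)** If $u$ is regular, the parameter ray $u$ lands at a point $p(u)\in\partial M$. The polynomial $z^2+p(u)$ is at most finitely renormalizable, its cycles are repelling, and its filled Julia set $K(u)$ is a dendrite. The dynamic ray $u$ lands at the critical value. Landing together is the equivalence relation generated by $u$-relatedness. The landing map extends continuously to the closed disk, with fibers the convex hulls of the equivalence classes.

This is classical for preperiodic $u$. For irrational $u$, a non-repelling cycle at an accumulation point of the ray would make $\nu$ periodic [K]. Infinite renormalizability would make $u$ a tuned angle for infinitely many periods $n$ [Do1], and each such $n$ satisfies (1). So Yoccoz's theorems apply [Hu]. For the description of $K(u)$, see [K, Do2].

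For regular $a,b$ we mate $p=p(a)$ with $q=\overline{p(b)}$. This glues $K(a)$ to $K(b)$ along *equal* angles. The *ray graph* has vertex set $K(a)\sqcup K(b)$ and one edge for each angle. Its components are the ray equivalence classes, or simply *classes*. We also regard them as sets of angles.

**(F2)** If all classes are trees of uniformly bounded diameter, the topological mating exists. If it exists, no class contains a cycle or an infinite simple path (Epstein; [PM, Propositions 4.3 and 4.12], [J, Proposition 2.5]). It exists when $a,b$ are strictly preperiodic and $p(a),p(b)$ lie in different limbs [T, Sh]. In that case every class is therefore a finite tree, and ray equivalence is closed.

**(F3)** Let $g_c(z)=z^4+c$, with $c$ in the connectedness locus $M_4$.

- (a) $g_c$ has at most one non-repelling cycle in $\mathbb C$ (the Fatou–Shishikura inequality; see [E]).
- (b) A repelling periodic point is the landing point of a positive finite number of rays, all of one period. Their landing persists under perturbation [GM].
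- (c) Suppose at least two rays land at each point of a repelling cycle. Among the sectors they bound at these points, the one of least angular width is called *characteristic*. It contains $c$ and no point of the cycle. The parameter rays at its two angles land at a common parameter $c_*$ and bound a wake containing $c$. For $g_{c_*}$, all rays with the angles of the given cycle land on a parabolic cycle [EMS, Sc].
- (d) Parabolic parameters of $M_4$ have trivial fibers [Sc]. Hence, if both angles of a sequence of wakes tend to a periodic angle $t$, the parts of $M_4$ in these wakes converge to the landing point of the parameter ray $t$.

The next lemma adapts the Douady–Sørensen argument. It determines the growth rate in our construction.

**Lemma 1.** *For every $R\ge1$ and $\varepsilon>0$ there is $\rho=\rho(R,\varepsilon)\ge 2$ with the following property. Let $c\in M_4$, and let $O,O'$ be repelling cycles of $g_c$ of periods at most $R$. Suppose that:*

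- *at least two rays land at each point of $O$, and at least $\rho$ at each point of $O'$;*
- *both characteristic angles of $O'$ lie within $1/\rho$ of one characteristic angle $t$ of $O$.*

*Then the Hausdorff distance between $O$ and $O'$ is less than $\varepsilon$.*

*Proof.* Otherwise take counterexamples $c_i,O_i,O_i'$ with $\rho\to\infty$. Along a subsequence, $c_i\to c_\infty$ and the cycles converge to distinct cycles $O_\infty,O'_\infty$.

If $O'_\infty$ were repelling, (b) would bound the period, and hence the number, of the rays of $O_i'$. So it is not repelling, and by (a) the cycle $O_\infty$ is. A ray $s$ landing on $O_\infty$ then lands on $O_i$ for large $i$. Thus the rays of $O_i$ have a fixed period, and we may assume that their landing pattern and $t$ are independent of $i$.

By (c) and (d), $c_\infty$ is the landing point of the parameter ray $t$. By (c), the ray $s$ lands on a parabolic cycle of $g_{c_\infty}$. This is a contradiction. ∎

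## 3. Construction of the angles

Fix open intervals $A,A'\subset(0,1)$ consisting of angles of two different limbs of $M$. We will choose an inverse branch $\psi$ of some $D^m$ and take $a\in A$ and $b=\psi(a)\in A'$. We speak of *P-words* and *P-related* angles for $u=a$, and of *Q-words* and *Q-related* angles for $u=b$.

### 3.1 Blocks

Consider the following data:

- a closed interval $I$ in the domain of $\psi$, with one of its two linear orders;
- inverse branches $\varphi_0,\dots,\varphi_3:I\to I$ of some $D^N$, with $\varphi_0I<\varphi_1I<\varphi_2I<\varphi_3I$;
- two involutions $\iota_P,\iota_Q$ of $\{0,1,2,3\}$, called the *type*.

For $a,x\in I$ and $X\in\{P,Q\}$, the *$X$-label* of $\varphi_d(x)$ is $d$ if $x\ge a$, and $\iota_X(d)$ if $x\le a$. If $x=a$, both labels are allowed. The data form a *block* if:

**(B1)** $D^j\varphi_d(I)\cap\operatorname{int}I=\emptyset$ for all $d$ and $0<j<N$.

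**(B2)** For each non-periodic $a\in\operatorname{int}I$, each point $\varphi_d(x)$ with $x\ne a$ has only one $X$-word of length $N$. For fixed $a$, this word $\omega_X(L)$ depends only on the $X$-label $L$ of the point.

By (W), the four words $\omega_X(L)$ are distinct. Moreover, a point $y$ with $D^Ny\in I$ has the word $\omega_X(L)$ exactly when it has the form $\varphi_d(D^Ny)$ and has label $L$. This follows from (W) if $D^Ny\neq a$, and by one-sided limits if $D^Ny=a$.

Let $\Lambda$ be the Cantor set generated by the $\varphi_d$. We identify it with $\{0,1,2,3\}^{\mathbb N}$, ordered lexicographically, so that $D^N$ is the shift. For a string $v=d_1\dots d_j$ we write $vx=\varphi_{d_1}\cdots\varphi_{d_j}(x)$. Then:

> Two points of $\Lambda$ are $X$-related if and only if they have a common $X$-label at every position.

Call a block *isolated* if $\varphi_dI\subset\operatorname{int}I$ for all $d$ and, for every non-periodic $a\in\Lambda$, every angle that is P- or Q-related to a point of $\Lambda$ lies in $\Lambda$. It suffices to check that all such angles lie in $I$. Indeed, their $D^N$-orbits then stay in $I$, and the description of the words $\omega_X(L)$ above applies at each step.

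**Lemma 2.** *For suitable $\psi$ there is an isolated block with $I\subset A$, $\psi(I)\subset A'$, and type $\iota_P=(01)(23)$, $\iota_Q=(02)$.*

*Proof.* Choose $a_0\in A$ and $b_0\in A'$ with the same reduced denominator $2^l$. Choose small disjoint closed intervals $I\subset A$, $J\subset A'$ centered at these points, so that $I\cup J$ avoids

$$D^ja_0,\quad D^jb_0,\quad 2^{-j}(I-\eta),\quad 2^{-j}(J-\eta)\qquad(j\ge1,\ \eta=0,1).$$

This is possible because the listed points, and the centers of the listed intervals, have denominators different from $2^l$ and accumulate only at $0$. For large $m$ and $\eta,\xi\in\{0,1\}$, define inverse branches of $D^m$ by

$$\psi_\eta:I\to J,\quad x\mapsto b_0+2^{-m}(x-\eta),\qquad\qquad \chi_\xi:J\to I,\quad z\mapsto a_0+2^{-m}(z-\xi).$$

Put $\psi=\psi_0$, $N=2m$ and $\varphi_{2\xi+\eta}=\chi_\xi\psi_\eta$. Give $I$ the reverse of the usual order. For $0<j<m$, the intervals $D^j\psi_\eta I$ and $D^j\chi_\xi J$ avoid $I\cup J$. This gives (B1).

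Now consider words of length $m$. The Q-word of $\psi_\eta(x)$ depends only on $\eta$. Its P-word is constant for $x$ on each side of $a$. We claim that $\psi_0(x)$ and $\psi_1(x')$ have the same P-word when $x,x'$ lie on opposite sides of $a$.

For $0<j<m$, the $j$-th image of the short interval between $\psi_1(a)$ and $\psi_0(a)$ avoids $a$. It is close to $D^jb_0$ if $j<l$, and equals $2^{j-m}[a-1,a]$ otherwise. So the first $m-1$ symbols agree. The last symbols agree because $x/2$ and $(x'-1)/2$ lie in the same half-circle. This proves the claim.

The same statements hold for $\chi_\xi$, with the roles of P and Q exchanged. As $x$ crosses $a$, the point $\psi_0(x)$ crosses $b$, while $\psi_1(x)$ stays on one side of $b$. So crossing $a$ has the effect of flipping $\eta$ in the P-word, and of flipping $\xi$ in the Q-word exactly when $\eta=0$. This is (B2) with the stated type.

If isolation failed for arbitrarily large $m$, a limit would give $y\notin\operatorname{int}I$ that is $u$-related to $a_0$, for $u=a_0$ or $u=b_0$. The only orbit that stays in the half-circle $[(u-1)/2,u/2]$ is the fixed point $0$. Hence $D^ly=0=D^la_0$. By (W), $y=a_0$, a contradiction. ∎

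### 3.2 Substitutions

We produce new blocks from old ones. The new branches are $x\mapsto\tau(d)x$, where $\tau(d)=we_d$ consists of a common prefix $w$ and a two-letter ending $e_d$. Exponents denote repetition; $113^k$ means $11$ followed by $k$ threes. Let $k\ge1$ and $r\ge4$.

| | old type $\iota_P;\ \iota_Q$ | $w$ | $e_0,e_1,e_2,e_3$ | new interval $I'$ | new type |
|---|---|---|---|---|---|
| S1 | (01)(23); (02) | $013$ | 21, 30, 32, 33 | $01I$ | (01)(23); (12) |
| S2 | (01)(23); (12) | $013$ | 21, 22, 23, 30 | $01I$ | (03)(12); (01) |
| S3 | (03)(12); (01) | $113^k$ | 21, 20, 13, 12 | hull of $113I\cup120I$ | (03)(12); (01) |
| S4 | (03)(12); (01) | $1^{r-2}$ | 21, 20, 13, 12 | $[(w12)^\infty,(w21)^\infty]$ | (03)(12); (01) |

In S1 and S2 the order is kept. In S3 and S4 it is **reversed**.

**Lemma 3.** *Each substitution yields a block of the stated type. S1, S2 and S3 preserve isolation.*

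*Proof.* We use the old order. In each row $\tau(d)I'\subset I'$, and the following holds.

**(S)** Every proper suffix of $\tau(d)$ sends $I'$ to points $\ge\max I'$, except for the one-letter suffix $0$ and, in S3 and S4, the one-letter suffix $1$. These exceptions send $I'$ to points $\le\min I'$.

For S1–S3 this is read off from the first three letters. For S4 put

$$s_j=(1^{r-1-j}\,2\,1^j)^\infty,\qquad s_0<s_1<\dots<s_{r-1}.\tag{2}$$

Then $I'=[s_0,s_1]$ and $1s_1=s_0$. The least point obtained from a non-exceptional suffix is $1^{r-2}2s_0=s_1$.

Property (S) and the old (B1) give the new (B1). Property (S) also shows that, for $a\in\operatorname{int}I'$ and $x\in I'$, the labels along $\tau(d)$ in $\tau(d)x$ are independent of $x$, except at the last letter. Along $w$ they equal the letters. At the penultimate letter they are, for $d=0,1,2,3$:

| | P-labels | Q-labels |
|---|---|---|
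| S1 | 2, 2, 3, 3 | 2, 3, 3, 3 |
| S2 | 2, 2, 2, 2 | 2, 2, 2, 3 |
| S3, S4 | 1, 1, 1, 1 | 2, 2, 1, 1 |

In each substitution the four last letters are distinct. The new $\iota_X$ is the permutation induced by the old $\iota_X$ on these last letters, and it preserves the penultimate $X$-label. This proves (B2).

For isolation, let $y$ be related to a point $x$ of the new Cantor set. Then $y$ lies in the old Cantor set. We determine its first three letters from right to left, using the labels.

In S1 and S2, $x$ begins with $013$. The third letter of $y$ is $2$ or $3$, which forces $y$ to begin with $01$. In S3, $x$ begins with $113$. The third letter of $y$ is $3$, or possibly $0$ for the P-relation. These force $y$ to begin with $113$ or $120$, respectively. In every case $y\in I'$. The inclusions $\tau(d)I'\subset\operatorname{int}I'$ follow from the old inclusions $\varphi_dI\subset\operatorname{int}I$. ∎

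Taking the reversal of order into account, this computation gives the following rule for S4:

$$\text{a new P-label }L\text{ corresponds to the old P-labels }1^{r-1}\kappa(L),\qquad\kappa=(02)(13).\tag{3}$$

### 3.3 The angles $a$ and $b$

Apply S1 and then S2 to the block of Lemma 2, and call the result *level $-1$*. Apply S3 to obtain *level $0$*; the integer $k$ will be fixed in Section 4. Both blocks are isolated. For $n\ge0$, pass from level $n$ to level $n+1$ by S4 with $r=r_n$. Here $(r_n)$ is any integer sequence with

$$r_n\ge4,\qquad (n+1)\mid r_n,\qquad r_n>\rho(R_n,2^{-n-1}),\qquad\text{where }R_n=r_0\cdots r_{n-1},\ R_0=1.\tag{4}$$

Write $I_n,\Lambda_n,N_n$ for the data at level $n$, so that $N_n=R_nN_0$ for $n\ge0$. The intervals $I_n$ shrink to a point $a\in\bigcap\Lambda_n$. Put $b=\psi(a)$.

At every level the sequence of $a$ begins with $1$. Hence it begins with the string $\tau(1)=w20$ of the next substitution. In particular $a\in\operatorname{int}I_n$, and its first P-label is $1$ at every level. The angle $a$ is recurrent, and it is not periodic by (B1). So $a$ and $b$ are irrational.

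**Lemma 4.** *The angles $a$ and $b$ are regular.*

*Proof.* Fix $n\ge N_0$. By (4), $n$ divides $R_j$ for large $j$. We use level-0 words.

The kneading sequence of $a$ is $\omega_P(L_1)\omega_P(L_2)\dots$, where the $L_t$ are the P-labels of $a$. If (1) held, the words $\omega_P(L_t)$ with $n\mid t$ could differ only in their last symbol. By (3), $L_{R_j}=\kappa^j(1)$ alternates between $1$ and $3$. So $\omega_P(1)$ and $\omega_P(3)$ would agree except in the last symbol. By (B1), the same is true of $\omega_P(1)$ and $\omega_P(2)$, which are the words of $\varphi_1(x)$ on the two sides of $a$. This is impossible for three distinct binary words.

The kneading sequence of $b$ consists of $m$ symbols followed by $\omega_Q(L_1')\omega_Q(L_2')\dots$, where the $L'_t$ are the Q-labels of $a$. If (1) held, at most two different words would occur with $n\mid t$, since each contains at most one position divisible by $n$.

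The level-$j$ sequence of $a$ contains $\tau(1)$ and $\tau(2)$, and hence the letters $1,2,3$. The last letter of $\tau(d)$ is the image of $d$ under $(01)(23)$. Thus the level-0 letters at positions divisible by $R_j$ include $2$, $3$ and one of $0,1$. These have three different Q-labels, a contradiction. ∎

**Lemma 5.** *Let $n\ge-1$.*

1. *Distinct Q-related points of $\Lambda_n$ have the form $v0a$, $v1a$, and lie strictly on one side of $a$.*
2. *The angle $a$ is P- and Q-related only to itself, and $b$ is Q-related only to itself.*

*Proof.* Call a Q-related pair in $\Lambda_n$ *enclosing* if $a$ lies weakly between its members; we include the pair $(a,a)$. Since $\iota_Q=(01)$, any Q-related pair $x<y$ has the form

$$x=v0x',\qquad y=v1y',\qquad (x',y')\text{ enclosing}.\tag{5}$$

For (1) it therefore suffices to show that $(a,a)$ is the only enclosing pair. We show that enclosing pairs in $\Lambda_n$ lie in $\Lambda_{n+1}$; induction then finishes the argument.

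Let $\tau$ be the next substitution. Put $f=(w21)^\infty$, the largest point of $\Lambda_{n+1}$ in the level-$n$ order. Let $Y$ be the largest member of any enclosing pair, which exists by compactness. Suppose $Y>f$. By (5), $Y=v1y'$ with $y'\le Y$, and $a$ begins with $v0$ or $v1$. Since $a$ begins with $w20$, there are three cases:

- If $|v|<|w|$, then $v1=1^j$ for some $j$, and $Y\le1^jY<Y$.
- If $v=w2$, then $Y\le w21Y<Y$.
- If $v$ begins with $w20$, then $Y<f$.

Each is a contradiction, so $Y\le f$.

Now let $x<y$ be enclosing, written as in (5). Either $a=v0a'$, or $a=v1a'$ with $a'\le y'\le f$. Split $a$ into strings $\tau(d)$. The letter $0$ occurs only at the end of $\tau(1)$. By (S), a letter $1$ that does not end a string is followed by a tail $\ge f$, and equality is excluded because $a$ is irrational.

So the letter after $v$ ends a string $\tau(0)=w21$ or $\tau(1)=w20$. Hence both $v0$ and $v1$ are concatenations of strings $\tau(d)$. Repeating with $(x',y')$ gives $x,y\in\Lambda_{n+1}$. This proves (1).

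By (1) and isolation, $a$ is Q-related only to itself. Since $D^mb=a$, the same holds for $b$ by (W).

For $n\ge1$, the endpoints of $I_n$ are the level-$n$ sequences $0^\infty$ and $3^\infty$. Both have P-labels $3^\infty$, so these rays land together at a periodic point of $K(a)$. The irrational ray $a$ lands elsewhere. Hence any ray landing with it has its angle in every $I_n$, and equals $a$. ∎

It follows that the P- and Q-relations are exactly the relations of landing together on $K(a)$ and $K(b)$.

## 4. The topological mating exists

**Proposition 6.** *If $k$ is large enough, independently of $(r_n)$, then all classes are trees of uniformly bounded diameter.*

*Proof.* In this proof, $\Lambda$ and $N$ refer to level $-1$, which does not depend on $k$. Put $Z=\bigcup_{0\le j<N}D^j\Lambda$. Since $D$ maps classes onto classes, isolation shows that $\Lambda$ and $Z$ are unions of classes.

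The set $Z$ contains the forward orbits of $a$ and $b$. Indeed, the orbit of $\varphi_0(a)\in\Lambda$ passes through $b$, because the Q-word of $\varphi_0(x)$ changes at $x=a$.

**Classes that eventually enter $\Lambda$.** By Lemma 5, a class in $\Lambda$ either consists of the rays at one point of $K(a)$, or is eventually mapped onto the class $\{a\}$. So every class under consideration is an iterated preimage of a tree of diameter at most $2$.

The preimage of a tree containing no critical value consists of two copies of it. If the tree contains one critical value, the two copies are joined at a vertex, and the diameter at most doubles. The classes of $a$ and $b$ are distinct, and neither is periodic. Thus doubling occurs at most twice along a backward orbit, and we obtain trees of diameter at most $8$.

**The remaining classes.** There is $\delta>0$, independent of $k$, such that any orbit avoiding $\Lambda$ visits

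$$E=\{x:\operatorname{dist}(x,Z)\ge\delta\}$$

infinitely often. To see this, note that $\Lambda$ is open and closed both in $Z$, by (B1), and in $D^{-N}\Lambda$. An orbit staying close to $Z$ therefore contains a $D^N$-orbit staying close to $\Lambda$. Its distance from $\Lambda$ is multiplied by $2^N$ at each step, and so must be zero.

As $k\to\infty$, the angle $a$ tends to $a_*=113^\infty\in\Lambda$, uniformly in $(r_n)$. The angles $a_*$ and $b_*=\psi(a_*)$ are strictly preperiodic and belong to different limbs. Call the classes of their mating *$*$-classes*. By (F2) they are finite trees and form a closed relation. By isolation, $Z$ is a union of $*$-classes.

Let $x\in E$, and let $C$ be its $*$-class. Choose disjoint closed intervals $J_y$, centered at the angles $y\in C$ and disjoint from $Z$. Take them so small that whenever angles in $J_y$ and $J_{y'}$ land together on $K(a_*)$, or on $K(b_*)$, so do $y$ and $y'$. By closedness, $x$ has a compact neighborhood $V$ such that all $*$-classes meeting $V$ lie in $\bigcup\operatorname{int}J_y$. Cover $E$ by finitely many such $V$. Let $\ell$ be the largest number of angles in the corresponding classes $C$.

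A *chain* is a sequence of angles, each P- or Q-related to the next, for the parameters $a,b$. Since relatedness is closed also in the parameter, compactness gives the following for all large $k$:

> A chain of at most $\ell+1$ terms starting in one of the chosen sets $V$ stays in the corresponding $\bigcup J_y$. A P-step from $J_y$ to $J_{y'}$ occurs only if $y,y'$ land together on $K(a_*)$. The same holds for Q-steps and $K(b_*)$.

Let $x_0,\dots,x_h$, with $h\le\ell$, be a chain in a class that never enters $\Lambda$. Choose $n$ with $D^nx_0\in E$ and with $2^{-n}$ smaller than every nonzero distance between the $x_i$. Define $y_i\in C$ by $D^nx_i\in J_{y_i}$. We claim that $y_i=y_j$ implies $x_i=x_j$.

Let $\tilde J_i$ be the component of $D^{-n}J_{y_i}$ containing $x_i$. Since $J_{y_i}$ avoids $Z$, the P-word and the Q-word of length $n$ are constant on $\tilde J_i$. By (W), either word together with $y_i$ determines $\tilde J_i$. Consecutive intervals share the word corresponding to the type of the step.

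In the list $\tilde J_i,\dots,\tilde J_j$, repeatedly merge consecutive steps of the same type, and delete steps whose ends have the same $y$. The ends of a deleted step are the same interval, so the first and last intervals are unchanged. Since $C$ is a tree and $y_i=y_j$, no step remains at the end. Thus $\tilde J_i=\tilde J_j$. This interval is shorter than $2^{-n}$, which proves the claim.

Consequently a chain of distinct angles has at most $\ell$ terms. A cycle would therefore have at most $\ell$ edges, and by the claim it would give a cycle in $C$. So these classes are trees of diameter at most $\ell$. ∎

Fix such a $k$. By (F2), the topological mating exists.

## 5. A quartic polynomial inside the mating

**Assume, for a contradiction, that the topological mating is conjugate to a rational map $F$.** Then there is a continuous surjection $\gamma:\mathbb T\to\hat{\mathbb C}$ with $F\gamma=\gamma D$, whose fibers are the classes.

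From now on $\Lambda=\Lambda_0$, and "label" means level-0 P-label unless stated otherwise. Put $G=F^{N_0}$ and $K=\gamma(\Lambda)$. The angles $3a,0a,1a,2a$ form a chain with steps P, Q, P. They make up a whole class, whose image we call $o$.

**Lemma 7.** *The labels divide $K\setminus\{o\}$ into four disjoint relatively open sets $B_L$, and $G:B_L\cup\{o\}\to K$ is a homeomorphism. The set $K$ is a dendrite.*

*Proof.* The first label is constant on each class in $\Lambda$ other than $\gamma^{-1}(o)$. This is clear for P-steps. For Q-steps it follows from Lemma 5: the two angles have the same first letter, and their tails lie on the same side of $a$. So the $B_L$ are well defined. They are relatively open because each $B_L\cup\{o\}$ is compact.

Every $x\in\Lambda\setminus\{a\}$ has exactly one shift preimage with label $L$. Taking this preimage preserves P-steps. It preserves Q-steps as well, because their two ends lie on the same side of $a$ and so receive the same letter. Hence $G:B_L\cup\{o\}\to K$ is a continuous bijection. Let $h_L$ be its inverse.

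The *piece* $h_{L_1}\cdots h_{L_n}(K)$ is the image of the compact set of angles with initial labels $L_1,\dots,L_n$. Angles with a common infinite label sequence are P-related. So a label sequence determines a point of $K$, and the diameters of the pieces tend to zero uniformly.

The four pieces of depth one contain $o$. By induction, any two pieces of depth $n$ are joined by a sequence of successively intersecting pieces of that depth. Thus $K$ is connected. Being a finite union of arbitrarily small continua, it is locally connected.

A Jordan curve in $K$ would lie in a single $B_L\cup\{o\}$. Applying $G$ repeatedly would place it in pieces of every depth, which is impossible. ∎

**Lemma 8.** *Near $K$, the map $G$ is topologically conjugate to a polynomial $g(z)=z^4+c$ near its filled Julia set. The conjugacy takes $K$ onto that set, $o$ to $0$, and $\gamma(a)$ to $c$.*

*Proof.* The set $\Lambda$ is a union of classes and is open in $D^{-N_0}\Lambda$. So $K$ is open in $G^{-1}K$. As a dendrite, $K$ does not separate the sphere.

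Let $V$ be a sufficiently small Jordan neighborhood of $K$, and let $U$ be the component of $G^{-1}V$ containing $K$. Then $U\cap G^{-1}K=K$, and $V\setminus K$ contains no critical value of $G$. By Lemma 7, $G:U\to V$ has degree $4$, and $o$ is its only critical point.

Uniformize $\hat{\mathbb C}\setminus K$ by the exterior of the unit disk. By reflection, $G$ induces a holomorphic map $h$ near the unit circle. It restricts to a degree-4 covering of the circle without critical points, as in the construction of external maps in [DH].

A non-repelling cycle of $h$ on the circle would be attracting or parabolic. It would attract a nonempty open set outside the circle, giving an open set whose $G$-orbit stays in $V$. But every nonempty open set contains the $\gamma$-image of an interval, and so is eventually mapped onto the sphere.

Thus all cycles of $h$ on the circle are repelling. By Mañé's theorem [Ma], a $C^2$ circle covering of degree greater than one, with no critical points and only repelling cycles, is expanding. So the circle has a thin annular neighborhood that compactly contains its preimage under $h$. This gives a polynomial-like restriction of $G$ with filled Julia set $K$. The straightening theorem [DH] completes the proof. ∎

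We now identify a neighborhood of $K$ with its image in the plane of $g$. Since $K$ is locally connected and has no interior, all cycles of $g$ in $\mathbb C$ are repelling.

### 5.1 The satellite cycles

For $n\ge1$, let $\Sigma_n$ be the class containing the endpoints of $I_n$, and put $\beta_n=\gamma(\Sigma_n)$. By continuity,

$$\beta_n\to c.\tag{6}$$

By Lemma 5, $\Sigma_n$ is the finite set of angles of a periodic point of $K(a)$, and each of them is Q-related only to itself. Their level-$n$ labels are $3^\infty$. By (3), all their level-0 labels lie in $\{1,3\}$.

Every other class in $\Lambda$ lies in a single component of $\mathbb T\setminus\Sigma_n$. For P-steps this is planarity. For Q-steps, a point of $\Lambda$ strictly between $v0a$ and $v1a$ is either $v0x$ with $x>a$ or $v1x$ with $x<a$. It has a label $0$ or $2$, so it is not in $\Sigma_n$.

Consequently the sets

$$K_H=\gamma(\Lambda\cap H),\qquad H\text{ a component of }\mathbb T\setminus\Sigma_n,$$

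partition $K\setminus\{\beta_n\}$ into open and closed subsets.

Now work at level $n\ge0$, with $r=r_n$. By (3), the angles $s_j$ of (2) have level-$n$ P-labels $1^\infty$. They therefore lie in $\Sigma_{n+1}$, and $g^{R_n}$ fixes $\beta_{n+1}$. For $0\le j\le r-2$, the $j$-th shift of $a$ begins with $1^{r-2-j}20$. Hence

$$0^\infty<s_0,\qquad s_j<D^{jN_n}a<s_{j+1}\quad(0\le j\le r-2).\tag{7}$$

So $K\setminus\{\beta_{n+1}\}$ has at least $r_n-1$ components, and **at least $r_n-1$ external rays of $g$ land at $\beta_{n+1}$**. We draw two consequences.

**(C1)** *The point $c$ has a unique external angle $\theta$. The sets $B_L$ are the four components of $K\setminus\{0\}$, and correspond to the four quarter-circles cut out by the preimages of $\theta$.*

Indeed, $c$ lies in the characteristic sector of the cycle of $\beta_{n+1}$, whose width is at most $1/(r_n-1)\to0$. Thus $c$ has one angle, and $K\setminus\{c\}$ is connected. By Lemma 7, so is each $B_L$.

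**(C2)** *The characteristic sector of the cycle of $\beta_n$ is based at $\beta_n$. Its closure contains no point $g^j(c)$ with $0<j<R_n$.*

Indeed, the component of $K\setminus\{\beta_n\}$ containing $c$ lies in $K_H$ for some $H\subset\operatorname{int}I_n$. By (B1), it contains none of these points $g^j(c)$ and no point of the cycle. So no other point of the cycle separates $\beta_n$ from $c$, and the characteristic sector must be based at $\beta_n$. Finally, $\beta_n$ is not postcritical because $a$ is irrational.

### 5.2 Orientation

We need to know how $K$ is embedded in the plane. Orient $\mathbb T$ according to the order of $I_0$.

**Lemma 9.** *After possibly replacing $g$ by its complex conjugate:*

1. *if three angles of $\Lambda$ lie in different components of $\mathbb T\setminus\Sigma_n$, the external angles of their images in $K$ have the same cyclic order as they do;*
2. *$B_1=\mathrm iB_3$.*

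*Proof.* Glue two closed disks, the P-disk and the Q-disk, along $\mathbb T$ to form a sphere $S$. By (F1), $\gamma$ extends to a continuous map $\pi:S\to\hat{\mathbb C}$ that factors through $K(a)$ on the first disk and through $K(b)$ on the second.

Let $\Sigma$ be $\Sigma_n$ or $\{a\}$, and put $z=\gamma(\Sigma)$. Then $\pi^{-1}(z)$ is the convex hull of $\Sigma$ in the P-disk. For each $s\in\Sigma$ choose nearby angles $s^-<s<s^+$. Form a Jordan curve $\lambda$ by following the Q-chord from $s^-$ to $s^+$, then the P-chord to the next $s^-$, and so on around the circle.

This curve bounds a small neighborhood of $\pi^{-1}(z)$. Orient $S$ so that $\lambda$ is its positively oriented boundary. This orientation does not depend on $\Sigma$, since the neighborhood always contains the small segment cut off by each Q-chord. The neighborhood contains the whole fiber $\pi^{-1}(z)$, so the winding number of $\pi\lambda$ about $z$ equals $\deg\pi$.

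Take $\Sigma=\Sigma_n$ and three angles in distinct components $H_1,H_2,H_3$, in positive cyclic order. The arcs in $K$ from $\beta_n$ to their images form a tripod, with legs in $K_{H_i}\cup\{\beta_n\}$. Choose a point on each leg very close to $\beta_n$. It has an angle in $H_i$ close to $\Sigma_n$, which we use as one of the $s^\pm$.

The loop $\pi\lambda$ then passes from the first leg to the second without meeting the third. This is because the chords involved have their endpoints in an arc disjoint from $H_3$, and the classes over $K_{H_3}$ lie in $H_3$. The same holds cyclically. So the winding number is $+1$ if the legs are in counterclockwise order, and $-1$ otherwise. Hence $\deg\pi=\pm1$. After complex conjugation if necessary, it is $+1$, and (1) follows.

Now take $\Sigma=\{a\}$, with $s^\pm$ the endpoints of $I_n$ for large $n$. The P-chord is collapsed by $\pi$. The Q-chord gives a small path in $K(b)$, whose image is a loop winding once around $c$.

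The angles $0s^-$ and $1s^+$ both have Q-label $1$. The two closed halves of $K(b)$ are each mapped homeomorphically onto $K(b)$, so we can lift the path by the inverse branches prescribed by $\omega_Q(1)$. This gives a $g$-lift of the loop from $\gamma(0s^-)\in B_3$ to $\gamma(1s^+)\in B_1$. Under $z^4+c$, a lift of a loop winding once around $c$ ends at $\mathrm i$ times its initial point. By (C1), $B_1=\mathrm iB_3$. ∎

**Lemma 10.** *For $n\ge1$, both characteristic angles of the cycle of $\beta_{n+1}$ lie within $4^{3-r_n}$ of one characteristic angle of the cycle of $\beta_n$.*

*Proof.* Write $R=R_n$ and $r=r_n$. Let $t_-<\theta<t_+$ be the characteristic angles at $\beta_n$, lifted to $\mathbb R$. Put $c_j=g^{jR}(c)$ and $\theta_j=4^{jR}\theta \bmod 1$.

Suppose first that $n$ is even. Then the orders at levels $n$ and $0$ agree. By (3), a level-$n$ label $L$ corresponds to level-0 labels $UL$, where $U$ is a fixed string of length $R-1$. So $\beta_n$ has labels $(U3)^\infty$, and the labels of $c_j$ begin with $U1$ for $j\le r-3$.

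By (7), for $1\le j\le r-2$ the point $\beta_{n+1}$ separates $\beta_n$, $c$ and $c_j$ from one another. Thus $c_j$ lies in the same sector at $\beta_n$ as $c$. Lemma 9(1) gives

$$t_-<\theta<\theta_j<t_+\qquad(1\le j\le r-2).$$

For $1\le j\le r-3$, pull back $[t_-,\theta_{j+1}]$ under multiplication by $4^R$ to an interval $[t,\theta_j]$. Its images under multiplication by $4^i$, for $0<i<R$, avoid $\theta$. Otherwise $g^{R-i}(c)$ would lie in the closed characteristic sector, contrary to (C2). The $R$-th image passes over $\theta$ exactly once.

Therefore the landing points of $t$ and $\theta_j$ have the same first $R-1$ labels. The $R$-th label for $t$ belongs to the quarter preceding $B_1$, which is $B_3$ by Lemma 9(2). So the landing point of $t$ has labels $(U3)^\infty$ and equals $\beta_n$. No angle of $\beta_n$ lies in $(t_-,t_+)$, and hence

$$\theta_j-t_-\le\theta_j-t=4^{-R}(\theta_{j+1}-t_-).$$

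Iterating gives $\theta_1-t_-\le4^{3-r}$. The characteristic sector at $\beta_{n+1}$ contains $c$ but neither $\beta_n$ nor $c_1$. Its angles therefore lie in $(t_-,\theta_1)$, as required.

If $n$ is odd, the order is reversed and $\kappa^n$ exchanges the labels $1$ and $3$. The mirror image of the argument applies, with $t_+$ in place of $t_-$. ∎

## 6. Proof of the theorem

Let $O_n$ be the cycle of $\beta_n$. For $n\ge1$, the cycles $O_n$ and $O_{n+1}$ have periods at most $R_n$. At least $r_n-1$ rays land at $\beta_{n+1}$, and $4^{3-r_n}\le1/r_n$. We may take $\rho$ to be integer-valued. Then Lemmas 1 and 10, together with (4), show that the Hausdorff distance between $O_n$ and $O_{n+1}$ is less than $2^{-n-1}$.

The cycle $O_1$ is a repelling fixed point of $z^4+c$, so $|\beta_1|>4^{-1/3}$. Thus every point of every $O_n$ has modulus at least

$$4^{-1/3}-\sum_{n\ge1}2^{-n-1}=4^{-1/3}-\tfrac12>0.$$

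But $\beta_n\to c$ by (6), so the preimage of $\beta_n$ in $O_n$ tends to $0$. This contradiction shows that $F$ does not exist.

The pair $p=p(a)$, $q=\overline{p(b)}$ therefore has property (3). It has property (1) by Lemma 4 and (F1), and property (2) by Proposition 6. Its limbs are non-conjugate by the choice of $A$ and $A'$.

Finally, approximate $p_0$ and $\overline{q_0}$ by Misiurewicz parameters in different limbs. These have trivial fibers [Sc]. Taking $A$ and $A'$ to be small intervals around their external angles therefore places $(p,q)$ in any prescribed neighborhood of $(p_0,q_0)$.

There are uncountably many sequences satisfying (4), and they give distinct angles $a$. The resulting parameters $p(a)$ are distinct because $a$ is the only external angle of the critical value, by Lemma 5. ∎
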